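\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\xb}{x_{\mathbf b}}
\newcommand{\yb}{y_{\mathbf b}}
\newcommand{\Qg}{Q_{\mathrm{gain}}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\fH}{\mathfrak H}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

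\begin{document}

\title[Steady Boltzmann flows in non-convex domains]{Optimal H\"older Regularity of Steady Boltzmann Flows in Non-convex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a non-convex domain with a diffusely reflecting wall, steady solutions of the Boltzmann equation can be discontinuous. We prove that their velocity averages are nevertheless regular, and we find the exact order. In every bounded $C^2$ domain, every steady hard-sphere solution with a Gaussian upper bound, of any size, is $C^{0,\frac12}$ up to the wall as a map into $L^1_v$. Its moments have gradients of size $O(\dist(x,\p\Om)^{-1/2})$, and it has bounded variation on bounded sets of velocities. At almost every point of the wall the moments obey a square-root law with an explicit coefficient. This is the rate predicted by Takata and Taguchi. In every smooth non-convex domain there is a solution for which the exponent $\frac12$ cannot be improved.
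\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A rarefied gas in a steady state is described by a density $F(x,v)\ge0$ of molecules with position $x$ and velocity $v$. It solves the stationary Boltzmann equation
\begin{equation}\label{Boltz}
v\cdot\nabla_xF=\Qg(F,F)-\nu(F)F .
\end{equation}
We consider hard spheres, for which
\[
\Qg(f,g)(v)=\int_{\R^3}\int_{\Sp}|(v-u)\cdot\sigma|\,f(v')g(u')\,d\sigma du,\qquad
\nu(f)(v)=2\pi\int_{\R^3}|v-u|f(u)\,du,
\]
with $v'=v-((v-u)\cdot\sigma)\sigma$ and $u'=u+v-v'$. The observable quantities, such as density, momentum, stress and heat flux, are built from the moments
\[
m_\varphi(x)=\int_{\R^3}\varphi(v)F(x,v)\,dv .
\]

Building on the $L^2$--$L^\infty$ method of Guo \cite{Guo}, Esposito, Guo, Kim and Marra \cite{EGKM} constructed bounded steady solutions in general smooth domains with a diffusely reflecting, nearly isothermal wall. Much is known about their regularity when the domain is \emph{strictly convex}. Chen, Hsia and Kawagoe \cite{CHK} bounded the first derivatives for the linearized equation. Chen and Kim \cite{CK1,CK2} proved weighted $C^{1,\beta}$ estimates, and $W^{1,p}$ estimates for $p<3$, for small solutions of the nonlinear equation.

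In a \emph{non-convex} domain, lines tangent to the wall enter the gas and carry jumps of $F$ with them. This was described by Sone and Takata \cite{ST}. It was proved by Kim \cite{Kim} for the evolution problem, and in \cite{EGKM} for steady solutions. For the evolution problem, Guo, Kim, Tonon and Trescases \cite{GKTT} showed that BV regularity propagates. Their bound depends on time and needs BV initial data, so it does not apply to steady solutions. For these, to our knowledge, the best results in non-convex domains are continuity away from the tangent lines \cite{EGKM} and the fractional Sobolev regularity of moments given by averaging lemmas \cite{GLPS}. The latter does not even imply continuity.

There is, however, a precise prediction. Takata and Taguchi \cite{TT} argued, with numerical support, that the gradients of the moments diverge at a smooth wall. At distance $r$ the predicted rate is $|\log r|$ at a flat wall or at the wall of a convex container, and $r^{-1/2}$ at a body of non-zero curvature. The logarithmic rate has been proved for the linearized equation in a slab \cite{CLT,CH}. We show that $r^{-1/2}$ is an upper bound for the nonlinear equation in every geometry, and that it is attained. The precise results are Theorems \ref{thm:main}--\ref{thm:sharp}.

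\begin{theorem}[Informal statement]
In any bounded $C^2$ domain with diffuse reflection, the moments of any steady solution with a Gaussian bound belong to $C^{0,\frac12}(\overline\Om)$ and satisfy $|\nabla m_\varphi|\lesssim\dist(x,\p\Om)^{-1/2}$. Both exponents are optimal in every smooth non-convex domain.
\end{theorem}

Our starting point is an idea of Kim and Lee \cite{KL}. They studied the evolution problem outside one uniformly convex obstacle with specular reflection, and proved $C^{0,\frac12-}$ regularity. An and Lee \cite{AL} later reached the endpoint. In that problem the difference quotients of the trajectories blow up at grazing velocities, but they are integrable in velocity at each \emph{fixed} position. One can therefore close an estimate for velocity integrals of the difference quotients of the solution, and these control the gain term pointwise. Such a seminorm does not require $F$ to be continuous, so it can also be used for diffuse reflection.

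Three new difficulties appear. First, the exit point of a trajectory jumps, and a general $C^2$ wall has no curvature bound from below and may have infinitely many tangencies. The differential inequalities of \cite{KL} are then unavailable. Second, the density emitted by the wall is itself unknown. Third, a steady solution of arbitrary size offers neither a short time nor a small amplitude with which to close the estimate. For the last difficulty we use two classical sources of compactness, velocity averaging \cite{GLPS} and the compactness of the gain term discovered by Lions \cite{Lions}.

\begin{definition}\label{def:domain}
The domain $\Om\subset\R^3$ is bounded, open and connected, with $C^2$ boundary. Its outward unit normal is $n$, and $d(x)=\dist(x,\p\Om)$. Near $p\in\p\Om$ we write
\begin{equation}\label{graph}
\Om=\{p+X+Zn(p):X\perp n(p),\ Z<g(X)\},\qquad \II_p:=\nabla^2g(0).
\end{equation}
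We fix $r_0>0$ such that, for all $p\in\p\Om$, the open ball $B(p-r_0n(p),r_0)$ lies in $\Om$ and the open ball $\cO_p:=B(p+r_0n(p),r_0)$ is disjoint from $\overline\Om$.
\end{definition}

Thus $\II\le0$ if $\Om$ is convex, and $\II>0$ on a uniformly convex obstacle. Given a wall temperature $T:\p\Om\to(0,\infty)$, the diffuse reflection condition is
\begin{equation}\label{diffuse}
F(p,v)=W(p,v):=M_{T(p)}(v)J(p)\qquad\text{for }p\in\p\Om,\ n(p)\cdot v<0,
\end{equation}
where
\[
M_T(v)=\frac{1}{2\pi T^2}e^{-\frac{|v|^2}{2T}},\qquad J(p)=\int_{\R^3}(n(p)\cdot u)_+F(p,u)\,du .
\]

\section{Main Theorems and Plan of the Proof}

We always write $v=\la\om$ with $\la=|v|>0$ and $\om\in\Sp$, and $\langle v\rangle=\sqrt{1+|v|^2}$. For $x\in\overline\Om$ the backward exit length and exit point are
\[
\ell(x,\om)=\sup\{t\ge0:x-s\om\in\Om\text{ for all }0<s<t\},\qquad \xb(x,\om)=x-\ell(x,\om)\om .
\]
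Given $F$, put $\tau(s;x,v)=\la^{-1}\int_0^s\nu(F)(x-s'\om,v)\,ds'$, $\tau(x,v)=\tau(\ell(x,\om);x,v)$, and
\[
\cT\Sigma(x,v)=\frac1\la\int_0^{\ell(x,\om)}e^{-\tau(s;x,v)}\,\Sigma(x-s\om,v)\,ds .
\]
Integration of \eqref{Boltz} and \eqref{diffuse} along lines gives
\begin{equation}\label{Duhamel}
F(x,v)=e^{-\tau(x,v)}W(\xb(x,\om),v)+\cT[\Qg(F,F)](x,v).
\end{equation}

\begin{definition}[Solutions]\label{def:sol}
Fix $0<T_-\le T_+$, $0<\theta<1/(2T_+)$ and $A>0$. Let $T:\p\Om\to[T_-,T_+]$ be Borel. A solution is a Borel function on $\overline\Om\times(\R^3\setminus\{0\})$ which satisfies \eqref{Duhamel} and $0\le F\le Ae^{-\theta|v|^2}$ at every point.
\end{definition}

Every non-negative weak solution with a Gaussian bound has such a representative; see Lemma \ref{lem:rep}. Constants in $\lesssim$ may depend on $\Om,T_\pm,\theta,A$ and, when $T$ is Lipschitz, on its Lipschitz constant. The following existence result is used only to prove optimality.

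\begin{lemma}[Existence, {\cite[Theorem 1.1]{EGKM}}]\label{lem:EGKM}
Let $\p\Om$ be smooth. There are $\e_0,C>0$ with the following property. If $\|T-1\|_\infty\le\e\le\e_0$, then \eqref{Boltz}, \eqref{diffuse} has a non-negative weak solution with $\iint(F-M_1)\,dxdv=0$ and
$|F-M_1|\le C\e\langle v\rangle^{-5}\sqrt{M_1}$ a.e.\ in $\Om\times\R^3$ and on $\p\Om\times\R^3$. It is the only solution with this mass and this bound.
\end{lemma}

The next two definitions contain the main objects of the proof.

\begin{definition}[Shadow]\label{def:shadow}
For $x\in\overline\Om$, the visible region, the shadow, and the edge of the shadow are
\begin{gather*}
\cV_x=\{x-s\om:\om\in\Sp,\ 0<s<\ell(x,\om)\},\\
\cS_x=\bigcup_{p\in\p\Om}\ \bigcup_{t\ge1}\big(x+t(\cO_p-x)\big),\qquad \Gamma_x=\overline\Om\cap\p\cS_x .
\end{gather*}
The visible part $\Lambda_x$ of the wall consists of all $p\in\p\Om\setminus\{x\}$ for which the open segment $(x,p)$ lies in $\Om$.
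\end{definition}

\begin{definition}[Seminorms]\label{def:H}
Let $w(v)=e^{\theta|v|^2/2}$ and
\[
\|g\|_*=\sup_{v_0\in\R^3,\ 0<\rho\le1}\ \rho^{-3/2}\int_{B(v_0,\rho)}w|g|\,dv .
\]
Write $F(x)=F(x,\cdot)$. For $0<\delta\le\diam\Om$ set
\begin{align*}
\fH^\delta_{gas}&=\sup_{\delta\le r\le\diam\Om}\ \sup_{\substack{x,y\in\overline\Om\\|x-y|\le r}}\frac{\sqrt{d(x)+r}}{r}\,\|F(x)-F(y)\|_*,\\
\fH^\delta_{wall}&=\sup_{\delta\le r\le\diam\Om}\ \sup_{\substack{x,y\in\p\Om\\|x-y|\le r}}\frac{|J(x)-J(y)|}{r}.
\end{align*}
\end{definition}

The first seminorm is modeled on $\fH_{sp}$ of \cite{KL}. Because $\delta>0$, both are finite for every solution.

\begin{theorem}[Main theorem]\label{thm:main}
Let $\Om$ be as in Definition \ref{def:domain}, let $T$ be Lipschitz, and let $F$ be a solution. Then, for all distinct $x,y\in\overline\Om$,
\begin{equation}\label{main}
\int_{\R^3}\sqrt w\,|F(x,v)-F(y,v)|\,dv\lesssim\|F(x)-F(y)\|_*\lesssim\frac{|x-y|}{\sqrt{d(x)+|x-y|}} .
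\end{equation}
Moreover, for measurable $\varphi$ with $|\varphi|\le\sqrt w$, the following hold.
\begin{enumerate}
\item[(i)] The moment $m_\varphi$ belongs to $C^{0,\frac12}(\overline\Om)$, is locally Lipschitz in $\Om$, and satisfies $|\nabla m_\varphi|\lesssim d^{-1/2}$. Hence $m_\varphi\in W^{1,p}(\Om)$ for all $1\le p<2$. The same is true of $w(v)\Qg(F,F)(\cdot,v)$, uniformly in $v$.
\item[(ii)] The restriction of $m_\varphi$ to $\p\Om$ is Lipschitz, and so is $J$.
\item[(iii)] $F\in BV(\Om\times\{|v|<R\})$ for every $R$.
\end{enumerate}
\end{theorem}

If $p\in\p\Om$, $v\perp n(p)$ and $\II_p(v,v)>0$, then $\ell(p,\om)>0$. In this case
\[
[F](p,v):=F(p,v)-W(p,v)
\]
is the jump between the molecules that arrive tangentially and those that the wall emits. We call $p$ \emph{regular} if $n(\xb(p,\om))\cdot\om\neq0$ for a.e.\ unit vector $\om\perp n(p)$ with $\II_p(\om,\om)>0$. For a convex container with one convex obstacle removed, every point of the wall is regular.

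\begin{theorem}[Square-root law]\label{thm:law}
Under the assumptions of Theorem \ref{thm:main}, almost every $p\in\p\Om$ is regular. If $p$ is regular and $\varphi$ is continuous with polynomial growth, then as $r\downarrow0$
\begin{equation}\label{law}
m_\varphi(p-rn(p))=m_\varphi(p)+c_\varphi(p)\sqrt r+o(\sqrt r),
\end{equation}
where, with $dv$ the Lebesgue measure on the tangent plane,
\[
c_\varphi(p)=\int_{\{v\perp n(p),\ \II_p(v,v)>0\}}\sqrt{2\,\II_p(v,v)}\ \varphi(v)\,[F](p,v)\,dv .
\]
\end{theorem}

\begin{theorem}[Optimality]\label{thm:sharp}
Let $\Om$ be smooth and not convex. For every $\e>0$ there are a smooth $T$ with $\|T-1\|_\infty\le\e$ and a solution whose density $m_1$ belongs neither to $H^1(\Om)$ nor to $C^{0,\beta}(\overline\Om)$ for any $\beta>\frac12$.
\end{theorem}

\begin{remark}
Theorems \ref{thm:main} and \ref{thm:law} assume no smallness of $A$ or of $T_+-T_-$, but they do not assert that large solutions exist. The constant in \eqref{main} comes from a compactness argument and is not explicit.
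\end{remark}

\subsection{A roadmap}
\emph{Step 1} (Shadows). The wall is the boundary of a union of balls $\cO_p$, and the shadow of each ball is convex. It follows that $\Gamma_x$ lies in finitely many Lipschitz surfaces, uniformly in $x$, however many tangencies there are. When $x$ moves by $r$, the shadow of a ball turns by an angle $O(r/\sqrt{d(x)+r})$. These two facts bound the velocity integral of the variation of $\ell$ at each fixed $x$ (Proposition \ref{prop:length}). They also show that signed averages of \emph{bounded} wall data are Lipschitz in the interior and along the wall (Proposition \ref{prop:wall}).

\emph{Step 2} (Closing the seminorms). As in \cite{KL}, a difference of \eqref{Duhamel} is bounded by a geometric term plus the seminorms. The factor in front of the seminorms is not small. However, if the seminorms blew up along a sequence, the normalized differences would tend to zero weakly. We show that the wall term and the collision term then become negligible in the strong norm, which is a contradiction (Proposition \ref{prop:H}).

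\emph{Step 3} (The horizon). Once \eqref{main} is known, the collision term contributes only $O(r)$ to \eqref{law}. The term $\sqrt r$ comes from the directions between the tangent plane and the horizon seen from height $r$.

\section{Preliminaries}

For hard spheres, Carleman's representation reads
\begin{equation}\label{Carleman}
\Qg(f,g)(v)=2\int_{\R^3}\frac{f(v+a)}{|a|}\int_{a^\perp}g(v+b)\,db\,da
=2\iint f(u)g(b)\,\boldsymbol\delta\big((u-v)\cdot(b-v)\big)\,du\,db,
\end{equation}
where $\boldsymbol\delta$ is the Dirac mass. Hence $\Qg$ is symmetric. For every $v$, its value is unchanged if $f$ or $g$ is modified on a null set.

\begin{lemma}[Nonlinear estimates]\label{lem:Q}
We have $\int\sqrt w|g|\,dv\lesssim\|g\|_*\lesssim\|wg\|_{L^2}$ and $|\nu(g)|\lesssim\langle v\rangle\|g\|_*$. If $|G|\lesssim e^{-\theta|v|^2}$, then
\begin{equation}\label{kernel}
w(v)|\Qg(g,G)(v)|\lesssim\int_{\R^3}\frac{e^{-\theta|u-v|^2/4}}{|u-v|}\,w(u)|g(u)|\,du\lesssim\|g\|_* .
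\end{equation}
For $\eta\le1$, the region $|u-v|\le\eta$ contributes $O(\eta^{1/2}\|g\|_*)$ to this integral. If $0\le f\le Ae^{-\theta|v|^2}$, then
\begin{equation}\label{Qbound}
\Qg(f,f)\lesssim\langle v\rangle e^{-\theta|v|^2},\qquad \Qg(f,f)\le2A\,\nu(f).
\end{equation}
\end{lemma}

\begin{proof}
The first assertions follow by summing over unit balls and by the Cauchy--Schwarz inequality. Put $\zeta=|v-u|$ and $q=v\cdot(v-u)/\zeta$. The integral of $|G|$ over $v+(u-v)^\perp$ is $O(e^{-\theta q^2})$, and $w(v)/w(u)=e^{\theta q\zeta-\theta\zeta^2/2}$. Since $q\zeta-q^2\le\zeta^2/4$, the first inequality in \eqref{kernel} follows. The shell $\zeta\sim2^{-j}\le1$ contributes $O(2^{-j/2}\|g\|_*)$, and the region $\zeta\ge1$ is summed over unit balls.

The first bound in \eqref{Qbound} follows from $|v'|^2+|u'|^2=|v|^2+|u|^2$. For the second, use the symmetry in \eqref{Carleman} to restrict to $|b|\le|a|$, and bound $f(v+b)$ by $A$.
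\end{proof}

In particular, under a common majorant $Ce^{-\theta|v|^2}$, convergence in $L^1_v$ implies convergence in $\|\cdot\|_*$.

Part (i) of the next lemma is a form of the compactness found by Lions \cite{Lions}. Part (ii) allows one argument to concentrate on surfaces, as the difference quotients of a discontinuous function do.

\begin{lemma}[Weak continuity]\label{lem:weak}
(i) Suppose that $f_n\rightharpoonup f$ weakly-$*$ in $L^\infty(\R^3)$ with a common Gaussian majorant, and that $v_n\to v$. Then $\Qg(f_n,f_n)(v_n)\to\Qg(f,f)(v)$ and $\nu(f_n)(v_n)\to\nu(f)(v)$.

(ii) Suppose that $\sup_n\|g_n\|_*<\infty$ and $\int g_n\varphi\to0$ for all $\varphi\in C_c(\R^3)$. Suppose also that $|G_n|\lesssim e^{-\theta|v|^2}$ and $G_n\to G$ in $L^1$. Then, for every $R$,
\[
\sup_{\om\in\Sp}\int_0^R\Big(|\Qg(g_n,G_n)(\la\om)|+|\nu(g_n)(\la\om)|\Big)d\la\to0 .
\]
\end{lemma}

\begin{proof}
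(i) After a translation we may assume $v_n=v=0$. The functions $\phi_n(\sigma)=\int_0^\infty f_n(t\sigma)\,t\,dt$ converge weakly in $L^2(\Sp)$. By \eqref{Carleman}, $\Qg(f_n,f_n)(0)=2\langle\phi_n,\mathcal F\phi_n\rangle$, where $\mathcal F\phi(\sigma)$ is the integral of $\phi$ over the great circle orthogonal to $\sigma$. On spherical harmonics of degree $k$, $\mathcal F$ acts as multiplication by $2\pi P_k(0)$, with $P_k$ the Legendre polynomial. Since $P_k(0)\to0$, $\mathcal F$ is compact, and the claim follows. The claim for $\nu$ is immediate.

(ii) The functions $\sqrt w\,g_n$ are bounded in $L^1$, so $\nu(g_n)\to0$ locally uniformly. Choose $\tilde G\in C_c(\R^3)$, with the same majorant as $G_n$, such that $\|G-\tilde G\|_{L^1}<\e$. The kernel of $g\mapsto\Qg(g,\tilde G)$ is continuous off the diagonal and is $O(|u-v|^{-1})$. By Lemma \ref{lem:Q}, a continuous cutoff at $|u-v|\sim\eta$ causes an error $O(\eta^{1/2})$. Hence $\Qg(g_n,\tilde G)\to0$ locally uniformly.

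It remains to treat $E=|G_n-\tilde G|$, for which $\|E\|_{L^1}<\e$ when $n$ is large. Fix $\om$ and $0<\eta<\frac16$, and write $u=u_1\om+u_\perp$ with $u_\perp\perp\om$. For $v=\la\om$, cover the tube $|u_\perp|\le\eta$ by the balls $B(v+j\eta\om,2\eta)$, $j\in\mathbb Z$. By \eqref{kernel}, the tube contributes at most
\[
C\eta^{1/2}+C\sum_{j>4}\frac{e^{-\theta j^2\eta^2/16}}{j\eta}\,\eta^{3/2}\le C\eta^{1/2}|\log\eta|
\]
to $\Qg(|g_n|,E)(v)$.

Now let $|u_\perp|>\eta$. The monic quadratic $\la\mapsto(u-\la\om)\cdot(b-\la\om)$ has discriminant $D=(u_1-b_1)^2-4u_\perp\cdot b_\perp$. This is an affine function of $b_\perp$ with gradient of length at least $4\eta$. By the coarea formula and H\"older's inequality,
\begin{align*}
\int_\R\int E(b)\,\boldsymbol\delta\big((u-\la\om)\cdot(b-\la\om)\big)\,db\,d\la
&=2\int_{D>0}\frac{E}{D^{1/2}}\,db\\
&\le2\|E\|_{L^1}^{1/3}\Big(\int_{D>0}\frac{E}{D^{3/4}}\,db\Big)^{2/3}\lesssim\e^{1/3}\eta^{-1/2}.
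\end{align*}
Integrate this against $|g_n(u)|\,du$. The upper limit in (ii) is therefore at most $CR\eta^{1/2}|\log\eta|+C\e^{1/3}\eta^{-1/2}$. Let $\e\to0$ and then $\eta\to0$.
\end{proof}

We use the averaging lemma of \cite{GLPS} in the following form. Let $K\subset\R^3$ be compact, and let $u_n$ and $v\cdot\nabla_xu_n$ be bounded in $L^2(\Om\times K)$. Then $\int_Ku_n\varphi\,dv$ is relatively compact in $L^2_{loc}(\Om)$ for every bounded $\varphi$.

We also need three changes of variables. For $x\in\overline\Om$ and $a\ge0$, polar coordinates give
\begin{equation}\label{polar}
\int_{\Sp}\int_0^{\ell(x,\om)}a(x-s\om)\,dsd\om=\int_{\cV_x}\frac{a(z)}{|z-x|^2}\,dz\lesssim\|a\|_{L^4(\Om)} .
\end{equation}
The map $\om\mapsto p=\xb(x,\om)$ is a bijection from $\{\ell(x,\cdot)>0\}$ onto $\Lambda_x$. By the area formula,
\begin{equation}\label{area}
d\om=\frac{|n(p)\cdot(p-x)|}{|p-x|^3}\,dS_p,\qquad\text{and}\qquad (n(x)\cdot\om)_+\,d\om\lesssim dS_p\quad\text{if }x\in\p\Om .
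\end{equation}
The last bound uses the second of the standard estimates
\begin{equation}\label{C2}
|n(p)-n(q)|\lesssim|p-q|,\quad |n(p)\cdot(p-q)|\lesssim|p-q|^2,\quad \ell(p,\om)\ge2r_0\,n(p)\cdot\om\qquad(p,q\in\p\Om).
\end{equation}
Finally, let $\cC_\eta$ denote any spherical cap of radius $\eta\le1$. If $\eta=\rho/(\rho+|v_0|)$, the directions of $B(v_0,\rho)$ are covered by a bounded number of such caps. Hence, for $\Phi\ge0$,
\begin{equation}\label{ballcap}
\rho^{-3/2}\int_{B(v_0,\rho)}\frac{\Phi(\om)}{\la}\,dv\lesssim\frac{\rho^{1/2}}{\eta}\,\sup_{\cC_\eta}\int_{\cC_\eta}\Phi\,d\om .
\end{equation}

\begin{lemma}[Pointwise representative]\label{lem:rep}
A weak solution of \eqref{Boltz}, \eqref{diffuse} with $0\le F\le A_0e^{-\theta|v|^2}$ a.e.\ agrees a.e.\ with a solution in the sense of Definition \ref{def:sol}. The constant $A$ depends only on $A_0,\theta,T_\pm,\Om$.
\end{lemma}

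\begin{proof}
Choose Borel versions of $F$ and $J$ that satisfy their bounds everywhere. Let $F_1$ be the right side of \eqref{Duhamel}. Then $F_1=F$ a.e., and $F_1$ agrees a.e.\ with the outgoing trace. We have $F_1\lesssim e^{-\theta|v|^2}$ everywhere: use the first bound in \eqref{Qbound} for $|v|\ge1$ and the second for $|v|\le1$.

Let $F_2$ be the right side of \eqref{Duhamel} with $\nu,\Qg,J$ computed from $F_1$. It obeys a bound of the same form. These coefficients have changed only on null subsets of $\Om$ and $\p\Om$. By \eqref{polar} and \eqref{area}, for \emph{every} $x$ we have $F_2(x,v)=F_1(x,v)$ for a.e.\ $v$ with $\ell(x,\om)>0$. Thus $F_1$ and $F_2$ have the same $\nu,\Qg$ in $\Om$ and the same $J$, and $F_2$ is a solution.
\end{proof}

\section{Geometric Lemmas}

The shadow $\cS_x$ is open and disjoint from $\cV_x$. In the other direction,
\begin{equation}\label{blocked}
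t\ge\ell(x,\om),\ t>0\quad\Longrightarrow\quad x-s\om\in\overline{\cO_p}\ \text{ for some }s\in(0,t],\ p\in\p\Om,
\end{equation}
and then $x-t\om\in\overline{\cS_x}$. Indeed, if $\ell(x,\om)>0$, take $s=\ell(x,\om)$. Otherwise $x-s\om\notin\Om$ for some arbitrarily small $s>0$, and we take for $p$ the nearest point of the wall. Since $\p\Om\subset\overline{\cS_x}$, we also have $\dist(z,\Gamma_x)=\dist(z,\cS_x)$ for $z\in\cV_x$.

It is classical that a bounded union of balls of a fixed radius has finite perimeter. The same argument applies to shadows, uniformly in the point of view.

\begin{lemma}[Size of the edge]\label{lem:edge}
For each $x\in\overline\Om$, the set $\Gamma_x$ lies in a bounded number of bi-Lipschitz images of $\Sp$, with constants depending only on $\Om$. In particular $\Gamma_x$ is rectifiable, and for every ball $B$ of radius $\rho$ and every $e>0$,
\begin{equation}\label{edge}
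\mathcal H^2(\Gamma_x\cap B)\lesssim\rho^2,\qquad |\{z\in B:\dist(z,\Gamma_x)\le e\}|\lesssim e\rho^2 .
\end{equation}
\end{lemma}

\begin{proof}
Choose points $c_1,\dots,c_m$ such that each $\cO_p$ contains one of the balls $B_j=B(c_j,r_0/2)$. Fix an open ball $B_*$ containing $\overline\Om$ and all $\cO_p$. The set
\[
K_p=B_*\cap\bigcup_{t\ge1}\big(x+t(\cO_p-x)\big)
\]
is open and convex. If $B_j\subset\cO_p$, its gauge function centered at $c_j$ is $(2/r_0)$-Lipschitz and is at least $|z-c_j|/\diam B_*$. The infimum $\gamma_j$ of these gauges over all such $p$ has the same two properties, and it is homogeneous of degree one about $c_j$. Thus $\{\gamma_j=1\}$ is a bi-Lipschitz radial graph over $\Sp$. Since $\cS_x\cap B_*=\bigcup_j\{\gamma_j<1\}$, we get $\Gamma_x\subset\bigcup_j\{\gamma_j=1\}$. The bounds \eqref{edge} hold for each graph; the second is trivial if $e\ge\rho$.
\end{proof}

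\begin{lemma}[Shift of a shadow]\label{lem:shift}
Let $x,y\in\overline\Om$ and $|x-y|\le r\le\diam\Om$. Suppose that $t>0$ and $\ell(y,\om)\le t<\ell(x,\om)$. Then $z=x-t\om$ satisfies
\begin{align}
\dist(z,\Gamma_x)&\lesssim r+\frac{rt}{\sqrt{d(x)+r}},\label{shift1}\\
\dist(z,\Gamma_x)&\le\frac{rt}{\ell(y,\om)}&&\text{if }\ell(y,\om)>0,\label{shift2}\\
\dist(z,\Gamma_x)&\lesssim rt&&\text{if }x,y\in\p\Om\text{ and }\ell(y,\om)\ge r.\label{shift3}
\end{align}
\end{lemma}

\begin{proof}
A dilation about $x$ gives
\begin{equation}\label{dilate}
\dist(z,\Gamma_x)\le\frac ta\,\dist(x-a\om,\cO_p)\qquad\text{for }0<a\le t,\ p\in\p\Om .
\end{equation}
With $a=\ell(y,\om)$ and $p=\xb(y,\om)$ this is \eqref{shift2}. For \eqref{shift3} make the same choice, and put $h=y-x$. By \eqref{C2}, $|n(p)\cdot h|\lesssim ra$. If $c$ is the center of $\cO_p$, then
\[
|x-a\om-c|^2-r_0^2=2r_0\,n(p)\cdot h+|h|^2\lesssim ra .
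\]
So $\dist(x-a\om,\cO_p)\lesssim ra$, and \eqref{shift3} follows.

For \eqref{shift1}, take $s$ and $p$ from \eqref{blocked} applied to $y$, and let $c$ be the center of $\cO_p$. The monic quadratic $f(a)=|y-a\om-c|^2-r_0^2$ satisfies $f(0)\ge2r_0d(y)$ and $f(s)\le0$. Therefore
\[
f(a)\le(a-s)\Big(a-\frac{2r_0d(y)}{s}\Big)\qquad\text{for }a\ge s .
\]
The right side is non-positive if $a\le\sqrt{2r_0d(y)}$, and it is at most $r$ if $a\le\sqrt r$. Let $a_1$ be the larger of these two thresholds, so that $a_1\gtrsim\sqrt{d(x)+r}$. For $a=\max\{s,\min\{t,a_1\}\}$ we have $f(a)\le r$. Hence $\dist(x-a\om,\cO_p)\lesssim r$, and \eqref{dilate} gives \eqref{shift1}.
\end{proof}

\section{Grazing Singularity}

For two points $x,y$ we abbreviate
\[
\Delta\ell=|\ell(x,\om)-\ell(y,\om)|,\qquad \xb=\xb(x,\om),\qquad \yb=\xb(y,\om).
\]
Note that $|\xb-\yb|\le|x-y|+\Delta\ell$.

\subsection{Averaging the exit length}

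\begin{proposition}\label{prop:length}
Let $x,y\in\overline\Om$ and $|x-y|\le r\le\diam\Om$. Then
\begin{align}
\int_{\cC_\eta}\Delta\ell\,d\om&\lesssim\frac{\eta\,r}{\sqrt{d(x)+r}},\label{len1}\\
\int_{\Sp}\Delta\ell\,d\om&\lesssim r\qquad\text{if }x,y\in\p\Om.\label{len2}
\end{align}
If $r\le\e\le\frac12$, then
\begin{equation}\label{len3}
\int_{\{\ell(x,\om),\,\ell(y,\om)\ge\e\}}\Delta\ell\,d\om\lesssim\frac r\e,\qquad
\int_{\{\ell(x,\om),\,\ell(y,\om)\le2\e\}}\Delta\ell\,d\om\lesssim r|\log r|+\e\sqrt r .
\end{equation}
For every rotation $O$ and every $a>0$,
\begin{align}
\int_{\Sp}|\ell(x,O\om)-\ell(x,\om)|\,d\om&\lesssim|O-I|,\label{len4}\\
\int_{\cC_\eta}\int_0^{\min\{a,\ell(x,\om)\}}\frac{ds\,d\om}{\sqrt{d(x-s\om)}}&\lesssim\eta^{3/2}a^{1/2}.\label{len5}
\end{align}
\end{proposition}

\begin{proof}
Since $d(x)+r$ and $d(y)+r$ are comparable, it suffices by symmetry to estimate the positive part of $\ell(x,\om)-\ell(y,\om)$. Its integral over a set of directions equals $\int_E|z-x|^{-2}dz$, where $E$ consists of the corresponding points $z$ in Lemma \ref{lem:shift}.

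For dyadic $t\lesssim1$, the set $P_t=\{x-s\om:\om\in\cC_\eta,\ t/2<s\le t\}$ is covered by $O(1/\eta)$ balls of radius $\eta t$. If $E\cap P_t$ lies within distance $e_t$ of $\Gamma_x$, then \eqref{edge} and the trivial volume bound give
\begin{equation}\label{shell}
\int_{E\cap P_t}\frac{dz}{|z-x|^2}\lesssim\eta\min\{e_t,t\}.
\end{equation}

For \eqref{len1}, use \eqref{shift1}. The shells with $t\le r$ contribute $O(\eta r)$, and those with $t<d(y)$ do not meet $E$. The number of remaining shells is $O(1+|\log(d(x)+r)|)$, which is $O((d(x)+r)^{-1/2})$. Summing \eqref{shell} proves \eqref{len1}. The same sum restricted to $t\le4\e$ gives the second bound in \eqref{len3}. The first bound follows from \eqref{shift2}, with $e_t=rt/\e$.

For \eqref{len2}, let $K$ be a large constant. The directions with $|n(x)\cdot\om|\le Kr$ contribute $O(r)$. If $n(x)\cdot\om<-Kr$, both lengths vanish. If $n(x)\cdot\om>Kr$, both are at least $r$ by \eqref{C2}, and \eqref{shift3} gives $e_t\lesssim rt$.

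For \eqref{len4}, suppose that $s>0$ and $\ell(x,O\om)\le s<\ell(x,\om)$. Then $x-sO\om\in\overline{\cS_x}$ by \eqref{blocked}, so \eqref{shell} applies with $e_t=|O-I|t$. The negative part is treated with $O^{-1}$.

Finally, $\int_{\Om\cap B}d^{-1/2}\lesssim\rho^{5/2}$ for any ball $B$ of radius $\rho$. So $P_t$ contributes $O(t^{-2}\eta^{-1}(\eta t)^{5/2})=O(\eta^{3/2}t^{1/2})$ to \eqref{len5}, and we sum over $t\le2a$.
\end{proof}

\subsection{Averaging rough wall data}
We consider two situations.
\begin{enumerate}
\item[(I)] $x,y$ lie in a fixed compact set $\Om'\subset\Om$, and $\chi(\om)=1$. Constants may depend on $\Om'$.
\item[(II)] $x,y\in\p\Om$, and $\chi(\om)=(n(x)\cdot\om)_+$.
\end{enumerate}

\begin{proposition}\label{prop:wall}
Let $j$ be a bounded Borel function on $\p\Om$, and let $\Psi$ be Lipschitz on $\Sp\times\p\Om$. In both situations,
\[
\Big|\int_{\Sp}\chi(\om)\big[j(\yb)\Psi(\om,\yb)-j(\xb)\Psi(\om,\xb)\big]\,d\om\Big|\lesssim\sup|j|\ \|\Psi\|_{C^{0,1}}\,|x-y| .
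\]
\end{proposition}

\begin{proof}
Normalize $\sup|j|=\|\Psi\|_{C^{0,1}}=1$. We may assume that $r=|x-y|$ is small and positive. In (II), replace $\chi$ by $(n(y)\cdot\om)_+$ in the first term, at a cost $O(r)$. By \eqref{area}, the two terms become integrals of $j\,dS_p$ over $\Lambda_y$ and $\Lambda_x$ against explicit densities.

\textbf{Step 1. Points visible from both $x$ and $y$.} In (I) the densities differ by $O(r)$. In (II) the density for $x$ is
\[
\Psi\Big(\frac{x-p}{|x-p|},p\Big)\,\frac{|n(x)\cdot(x-p)|\,|n(p)\cdot(x-p)|}{|x-p|^4}.
\]
It is bounded, so the region $t:=|x-p|\le2r$ contributes $O(r^2)$. Let $t>2r$. By \eqref{C2}, each factor of the numerator is $O(t^2)$ and changes by $O(rt)$ when $x$ is replaced by $y$. The densities thus differ by $O(r/t)$, and $1/t$ is integrable over $\p\Om$.

\textbf{Step 2. Points visible from only one of them.} By symmetry, it remains to prove that
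\begin{equation}\label{lost}
\int_{\{\om:\ \xb(x,\om)\in\Lambda_x\setminus\Lambda_y\}}\chi\,d\om\lesssim r .
\end{equation}
Take $\om$ in this set, not parallel to $y-x$, and put $z_s=x-s\om$.

In (I), $z_s\in\cV_y$ for $0<s<d(x)$, and we set $s_0=d(x)/2$. In (II), discard the directions with $\chi\le K\sqrt r$, which contribute $O(r)$, and set $s_0=\sqrt r$. If $K$ is large, \eqref{C2} gives $s_0<\ell(x,\om)$ and $n(y)\cdot(y-z_s)\ge Kr/2$ for $s\ge s_0$. Since $|y-z_{s_0}|^2\le4r$, the point $z_{s_0}$ lies in the interior ball at $y$, hence in $\cV_y$.

In both cases the condition $z_s\in\cV_y$ is open in $s\ge s_0$. It fails at $s=\ell(x,\om)$. Let $t$ be the first value at which it fails, and put $z=z_t$. As a limit of visible points, $z\notin\cS_y$, and $[y,z]\subset\overline\Om$. The open segment $(y,z)$ contains a point $p\in\p\Om$. This follows from $z\notin\cV_y$ if $z\in\Om$, and from $z\notin\Lambda_y$ if $z=\xb(x,\om)$. The segment is then tangent to the wall at $p$:
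\[
n(p)\cdot(z-y)=0 .
\]

Dilating $\cO_p$ about $y$ gives an open ball in $\cS_y$ whose boundary passes through $z$ with normal $\pm n(p)$. Hence $z\in\Gamma_y$. As $\Gamma_y$ misses this ball, its approximate tangent plane at $z$, if there is one, is $n(p)^\perp$. The radial projection $\pi(z')=(x-z')/|x-z'|$, restricted to $\Gamma_y$, then has Jacobian
\[
\operatorname{Jac}\pi(z)=\frac{|n(p)\cdot(z-x)|}{t^3}=\frac{|n(p)\cdot(y-x)|}{t^3}.
\]

In (I) this is $O(r)$, because $t\ge d(x)$. In (II) we have $t\ge\sqrt r$ and $|p-y|\le2t$, so $|n(p)\cdot(y-x)|\lesssim rt$ by \eqref{C2}. Moreover, $\om$ differs from $(y-p)/|y-p|$ by $O(r/t)=O(t)$, so $\chi(\om)\lesssim t$, again by \eqref{C2}. In both cases,
\begin{equation}\label{jac}
\chi(\pi(z))\operatorname{Jac}\pi(z)\le\frac{Cr}{|z-x|}.
\end{equation}

Thus each remaining direction is the image under $\pi$ of a point of $\Gamma_y\setminus B(x,s_0)$ at which either \eqref{jac} holds or there is no approximate tangent plane. Points of the second kind form an $\mathcal H^2$-null set. The area formula on rectifiable sets \cite[Theorem 2.91]{AFP} and \eqref{edge} bound the remaining part of \eqref{lost} by $Cr\int_{\Gamma_y}|z-x|^{-1}d\mathcal H^2\lesssim r$.
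\end{proof}

\section{$\fH_{gas,wall}$ estimates}

\subsection{Difference estimates}
Along a backward ray, a solution satisfies
\begin{equation}\label{ODE}
-\la\frac{d}{ds}F(x-s\om,v)=\big(\Qg(F,F)-\nu(F)F\big)(x-s\om,v),\qquad 0<s<\ell(x,\om),
\end{equation}
and it tends to $W(\xb,v)$ as $s\uparrow\ell(x,\om)$. For $h\in\R^3$ write $F^h(z,v)=F(z+h,v)$, and define
\[
\Sigma_h=\Qg(F^h-F,F^h+F)-F^h\,\nu(F^h-F)\qquad\text{if }z,z+h\in\Om,
\]
and $\Sigma_h=0$ otherwise. Where $z,z+h\in\Om$, Lemma \ref{lem:Q} gives
\begin{equation}\label{Sigma}
w(v)|\Sigma_h(z,v)|\lesssim\|F(z+h)-F(z)\|_*\lesssim1\qquad\text{for all }v .
\end{equation}

\begin{lemma}\label{lem:diff}
If $F$ is a solution and $x,\,y=x+h\in\overline\Om$, then
\begin{equation}\label{diff}
F(y,v)-F(x,v)=e^{-\tau(x,v)}\big[W(\yb,v)-W(\xb,v)\big]+\cT\Sigma_h(x,v)+O\Big(\frac{\Delta\ell}{\la\,w(v)}\Big).
\end{equation}
If $T$ is Lipschitz and $r\ge\max\{|h|,\delta\}$, then
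\begin{equation}\label{Wdiff}
|W(\yb,v)-W(\xb,v)|\lesssim(1+\fH^\delta_{wall})(r+\Delta\ell)\,e^{-\theta|v|^2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $m$ be the smaller of the two exit lengths. By \eqref{ODE} and the symmetry of $\Qg$, the function $D(s)=F(y-s\om,v)-F(x-s\om,v)$ solves $-\la D'+\nu(F)D=\Sigma_h$ on $(0,m)$, with coefficients evaluated at $(x-s\om,v)$. The right side of \eqref{ODE} is $O(1/w)$. Following the longer ray to its end, we get
\[
D(m-)=W(\yb,v)-W(\xb,v)+O\big(\Delta\ell/(\la w)\big).
\]
If $m=0$, the same holds for $D(0)$. Now integrate the equation for $D$. Replacing $m$ by $\ell(x,\om)$ in the exponential and in the integral causes an error of the same size. This proves \eqref{diff}. The bound \eqref{Wdiff} follows from $|J(p)-J(q)|\le\fH^\delta_{wall}\max\{|p-q|,\delta\}$.
\end{proof}

We also compare two sets of data on the same ray. Let $0\le f(z,v)\le Ae^{-\theta|v|^2}$, let $J'$ be bounded, and let $T_-\le T'\le T_+$. Let $F'$ be the right side of \eqref{Duhamel} formed with $\nu(f)$, $\Qg(f,f)$ and $M_{T'}J'$. Then $F'-F$ solves an equation with damping $\nu(f)\ge0$ and source $\Qg(f-F,f+F)-F\nu(f-F)$. By Lemma \ref{lem:Q},
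\[
\la w\,|F'-F|(x,v)\lesssim\big(|J'-J|+|T'-T|\big)(\xb)+\int_0^{\ell(x,\om)}a(x-s\om)\,ds,\qquad a(z):=\|f(z)-F(z)\|_* .
\]
With \eqref{polar} and \eqref{area} this yields
\begin{align}
\sup_{x\in\p\Om}\int(n(x)\cdot v)_+|F'-F|\,dv&\lesssim\|J'-J\|_{L^1}+\sup|T'-T|+\|a\|_{L^4},\label{stab1}\\
\sup_{x\in\overline\Om}\int|F'-F|\,dv&\lesssim\sup|J'-J|+\sup|T'-T|+\|a\|_{L^4}.\label{stab2}
\end{align}

\subsection{Continuity and compactness}

\begin{lemma}\label{lem:cont}
Let $F$ be a solution with continuous $T$. Then $J$ is continuous, $x\mapsto F(x)$ is continuous on $\overline\Om$ for $\|\cdot\|_*$, and $\nu(F)$ and $\Qg(F,F)$ are continuous on $\overline\Om\times\R^3$.
\end{lemma}

\begin{proof}
Let $f$ be a mollification in $x$ of the extension of $F$ by zero. Let $T'=T$, and let $J'$ be continuous. By Lemma \ref{lem:weak}(i), $\nu(f)$ and $\Qg(f,f)$ are continuous. By \eqref{len1}, $x\mapsto\ell(x,\cdot)$ is continuous into $L^1(\Sp)$. Dominated convergence shows that $x\mapsto F'(x)$ is continuous into $L^1(\langle v\rangle dv)$.

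We can make $\|a\|_{L^4}$ and $\|J'-J\|_{L^1}$ arbitrarily small. By \eqref{stab1}, $J$ is then a uniform limit of continuous functions. We may now take $J'=J$, and \eqref{stab2} gives the continuity of $F$ into $L^1_v$, hence for $\|\cdot\|_*$. The last assertion follows from Lemma \ref{lem:weak}(i).
\end{proof}

\begin{lemma}\label{lem:compact}
Let $F_n$ be solutions with the same $T_\pm,\theta,A$, and let $T_n\to T$ pointwise. Then a subsequence converges at every point to a solution $F$ with temperature $T$. If $T_n\to T$ uniformly, then $\sup_x\|F_n(x)-F(x)\|_*\to0$ along this subsequence.
\end{lemma}

\begin{proof}
Apply the averaging lemma to a countable dense set of test functions. Along a subsequence, $F_n(z)$ converges weakly-$*$ for a.e.\ $z$, and $J_n$ converges weakly-$*$ in $L^\infty(\p\Om)$. By Lemma \ref{lem:weak}(i), $\nu(F_n)$ and $\Qg(F_n,F_n)$ converge for a.e.\ $z$ and all $v$. By \eqref{polar}, for each $x$, the exponential and the last term in \eqref{Duhamel} converge for a.e.\ $\om$ and all $\la$.

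Fix $x\in\p\Om$. By \eqref{area}, $J_n(x)$ is the sum of a convergent sequence and of $\int_{\p\Om}k_nJ_n\,dS$, where $k_n$ is bounded and converges a.e. So $J_n(x)$ converges. It follows that $F_n(x,\cdot)$ converges a.e.\ for each $x\in\Om$. Now $\nu(F_n)$, $\Qg(F_n,F_n)$ and $J_n$ converge everywhere, and we can pass to the limit in \eqref{Duhamel} at every point. For the last claim, apply \eqref{stab1} and then \eqref{stab2}, with $f=F'=F_n$.
\end{proof}

\subsection{Uniform bound for the seminorms}

\begin{proposition}[Seminorm estimate]\label{prop:H}
If $T$ is Lipschitz, every solution satisfies $\fH^\delta_{gas}+\fH^\delta_{wall}\lesssim1$, uniformly in $\delta$.
\end{proposition}

\begin{proof}
Suppose not. Then there are numbers $\delta_n$ and solutions $F_n$, with the same $T_\pm,\theta,A$ and a common Lipschitz bound for $T_n$, such that
\[
H_n:=\fH^{\delta_n}_{gas}(F_n)+\fH^{\delta_n}_{wall}(F_n)\to\infty .
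\]
By the Arzel\`a--Ascoli theorem and Lemmas \ref{lem:cont} and \ref{lem:compact}, we may assume that
\begin{equation}\label{conv}
F_n\to F\quad\text{in }C(\overline\Om;\|\cdot\|_*).
\end{equation}
Objects formed from $F_n$ carry the index $n$. Throughout, $\delta_n\le r\le\diam\Om$.

\textbf{Step 1. The wall term.} In situation (I) fix $\varphi\in C^1_c(\R^3\setminus\{0\})$. In situation (II) let $\varphi=(n(x)\cdot v)_+$. We claim that, uniformly in $r$ and in $|x-y|\le r$,
\begin{equation}\label{wallterm}
\int\varphi\,e^{-\tau_n(x,v)}\big[W_n(\yb,v)-W_n(\xb,v)\big]\,dv=o(H_n)\,r .
\end{equation}

Let $\e>0$. Take a fine partition of unity $0\le\psi_i\in C_c^\infty(\R^3)$ on $\overline\Om$ and points $z_i\in\overline\Om\cap\operatorname{supp}\psi_i$. Put $\tilde\nu(z,v)=\sum_i\psi_i(z)\nu(F(z_i))(v)$. By \eqref{conv}, we can arrange that $|\nu(F_n)-\tilde\nu|\le\e\langle v\rangle$ in $\Om$ for large $n$. With $x$ fixed, define
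\[
E(p,v)=\exp\Big(-\frac1\la\int_0^{|x-p|}\tilde\nu(x-s\om,v)\,ds\Big),\qquad p\in\p\Om .
\]
This function is Lipschitz in $(p,\om)$ with constant $C_\e\langle v\rangle/\la$. Also $|e^{-\tau_n(x,v)}-E(\xb,v)|\lesssim\e\langle v\rangle/\la$. Omitting the argument $v$, we split
\begin{align*}
e^{-\tau_n}[W_n(\yb)-W_n(\xb)]={}&\big[(EW_n)(\yb)-(EW_n)(\xb)\big]+\big[E(\xb)-E(\yb)\big]W_n(\yb)\\
&+\big[e^{-\tau_n}-E(\xb)\big]\big[W_n(\yb)-W_n(\xb)\big].
\end{align*}

Multiply by $\varphi$ and integrate. To the first term apply Proposition \ref{prop:wall} with $j=J_n$. In (I) we take $\Psi=\int_0^\infty\varphi EM_{T_n(p)}\la^2d\la$, and in (II) we take $\Psi=\int_0^\infty EM_{T_n(p)}\la^3d\la$. The result is at most $C_\e r$. In both situations $\int\Delta\ell\,d\om\lesssim r$, by \eqref{len1} and \eqref{len2}. So the second term also gives at most $C_\e r$. By \eqref{Wdiff}, the third gives at most $C\e(1+H_n)r$, with $C$ independent of $\e$. This proves \eqref{wallterm}.

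\textbf{Step 2. Normalized differences.} In Steps 2--4 we prove that, uniformly in $r$, $|h|\le r$ and $x\in\overline\Om$,
\begin{equation}\label{volume}
\|\cT_n\Sigma_{n,h}(x,\cdot)\|_*=o(H_n)\,r .
\end{equation}
It suffices to take arbitrary sequences $r_n,h_n,x_n$ and to prove \eqref{volume} along a further subsequence. The left side is bounded, by \eqref{Sigma} and \eqref{ballcap}, so we may assume $r_n\to0$. Put
\[
g_n=\frac{F_n^{h_n}-F_n}{H_nr_n},\qquad G_n=F_n^{h_n}+F_n,\qquad
\varsigma_n=\frac{\Sigma_{n,h_n}}{H_nr_n}=\Qg(g_n,G_n)-F_n^{h_n}\nu(g_n),
\]
all set to zero where $z+h_n\notin\Om$. By the definition of $H_n$ and by \eqref{Sigma},
\begin{equation}\label{normalized}
\|g_n(z)\|_*\le d(z)^{-1/2},\qquad w(v)|\varsigma_n(z,v)|\lesssim d(z)^{-1/2}.
\end{equation}

For $\psi\in C^1_c(\Om\times\R^3)$, moving the difference onto $\psi$ gives $\iint g_n\psi=O(1/H_n)$. By \eqref{normalized}, it follows that $\iint g_n\Psi\to0$ for every continuous $\Psi(z,u)$ that has compact support in $z\in\Om$ and is $O(\langle u\rangle)$. Now let $\psi\in C_c(\Om\times\R^3)$. The weak form of the gain term gives $\iint\varsigma_n\psi=\iint g_n\Psi_n$, where
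\begin{align*}
\Psi_n(z,u)={}&\iint|(u-b)\cdot\sigma|\,G_n(z,b)\,\psi\big(z,u-((u-b)\cdot\sigma)\sigma\big)\,d\sigma db\\
&-2\pi\int|v-u|\,(F_n^{h_n}\psi)(z,v)\,dv .
\end{align*}
By \eqref{conv}, $\Psi_n/\langle u\rangle$ converges uniformly to a bounded continuous function. Hence $\varsigma_n\rightharpoonup0$ weakly-$*$ in $L^\infty_{loc}(\Om\times\R^3)$.

\textbf{Step 3. Moments of $g_n$.} Let $\varphi\in C^1_c(\R^3\setminus\{0\})$ have support $K$. By \eqref{diff}, \eqref{wallterm} and \eqref{len1},
\[
\int\varphi\,g_n\,dv=\int\varphi\,\cT_n\varsigma_n\,dv+o(1)\qquad\text{locally uniformly in }\Om .
\]
The operators $\cT_n$ are uniformly bounded on $L^q(\Om\times K)$ for $1\le q\le\infty$. By \eqref{conv}, they converge in operator norm.

By \eqref{normalized}, $\varsigma_n\mathbf 1_{d<\e}$ is $O(\sqrt\e)$ in $L^1$. For the other part put $u_n=\cT_n(\varsigma_n\mathbf 1_{d\ge\e})$. Both $u_n$ and $v\cdot\nabla_xu_n=\varsigma_n\mathbf 1_{d\ge\e}-\nu(F_n)u_n$ are bounded on $\Om\times K$. By Step 2, $u_n\rightharpoonup0$ in $L^2(\Om\times K)$. The averaging lemma gives $\int\varphi u_n\,dv\to0$ in $L^2_{loc}(\Om)$. Since $\e$ is arbitrary, $\int\varphi g_n\,dv\to0$ in $L^1_{loc}(\Om)$.

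Apply this to a countable dense family of $\varphi$, and use \eqref{normalized}, which also controls the mass near $v=0$. Along a subsequence, for a.e.\ $z$, we get $\int\varphi\,g_n(z,v)\,dv\to0$ for all $\varphi\in C_c(\R^3)$. Also $G_n(z)\to2F(z)$ in $L^1$. Lemma \ref{lem:weak}(ii) now shows that, for each $R$,
\[
b_n(z):=\sup_{\om}\int_0^R\Big(|\Qg(g_n,G_n)(z,\la\om)|+|\nu(g_n)(z,\la\om)|\Big)d\la\to0\qquad\text{for a.e.\ }z .
\]
Since $b_n\le C_Rd^{-1/2}$, we have $b_n\to0$ in $L^1(\Om)$.

\textbf{Step 4. Return to a fixed position.} Let $\rho\le1$ and $\eta=\rho/(\rho+|v_0|)$. By \eqref{normalized}, \eqref{ballcap} and \eqref{len5},
\[
\rho^{-3/2}\int_{B(v_0,\rho)}w\,|\cT_n\varsigma_n(x_n,v)|\,dv\lesssim(\rho\eta)^{1/2}.
\]
For $R\ge2$ this is $O(R^{-1/2})$, unless $\rho\ge1/R$ and $|v_0|\le R-1$. In the remaining case, \eqref{polar} and \eqref{len5} bound the left side by
\[
C_R\int_{\cV_{x_n}}\frac{b_n(z)}{|z-x_n|^2}\,dz\le C_R\big(\e^{1/2}+\e^{-2}\|b_n\|_{L^1}\big).
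\]
Let $n\to\infty$, then $\e\to0$, then $R\to\infty$. This proves \eqref{volume}.

\textbf{Step 5. Conclusion.} For $x,y\in\p\Om$ with $|x-y|\le r$,
\[
J_n(y)-J_n(x)=\int(n(x)\cdot v)_+\big[F_n(y,v)-F_n(x,v)\big]\,dv+O(r).
\]
Insert \eqref{diff} and use \eqref{wallterm}, \eqref{volume} and \eqref{len2}. This gives $\fH^{\delta_n}_{wall}(F_n)=o(H_n)$.

For $x,y\in\overline\Om$ with $|x-y|\le r$, we combine \eqref{diff}, \eqref{Wdiff}, \eqref{ballcap}, \eqref{len1} and \eqref{volume}:
\[
\|F_n(y)-F_n(x)\|_*\lesssim\big(1+\fH^{\delta_n}_{wall}(F_n)\big)\frac{r}{\sqrt{d(x)+r}}+o(H_n)\,r .
\]
Hence $\fH^{\delta_n}_{gas}(F_n)=o(H_n)$ as well. This contradicts the definition of $H_n$.
\end{proof}

\section{Regularity estimate and its sharpness}

\subsection{H\"older regularity: proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:H} with $\delta=r=|x-y|$ gives \eqref{main} and shows that $J$ is Lipschitz. Part (i) follows from \eqref{main} and Lemma \ref{lem:Q}. We insert these bounds into Lemma \ref{lem:diff} and \eqref{Sigma}. For $|x-y|\le r$ we obtain the pointwise estimate
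\begin{equation}\label{pointwise}
|F(y,v)-F(x,v)|\lesssim\frac1{\la\,w(v)}\Big(r+\Delta\ell+r\int_0^{\ell(x,\om)}\frac{ds}{\sqrt{d(x-s\om)}}\Big).
\end{equation}
Part (ii) follows from \eqref{pointwise}, \eqref{len2} and \eqref{len5}.

For (iii), note first that $\nabla_xF$ is a finite measure, by \eqref{main} and $d^{-1/2}\in L^1(\Om)$. For the velocity derivatives we use the theorem of Bouchut and Desvillettes \cite{BD}. For hard spheres in $\R^3$, it bounds $\|\nabla_v\Qg(f,f)\|_{L^2}$ by polynomially weighted $L^1$ and $L^2$ norms of $f$. So $S=\Qg(F,F)$ satisfies $\sup_z\|\nabla_vS(z,\cdot)\|_{L^2}\lesssim1$.

Let $X$ be the identity or a skew-symmetric matrix of norm one. For small $r>0$ put $\tilde v=e^{rX}v$ and $\tilde\om=\tilde v/|\tilde v|$. Divide \eqref{ODE} by the speed, and subtract the equations for $v$ and $\tilde v$, as in Lemma \ref{lem:diff}. Corresponding points of the two rays are at distance $O(r)$, and $\nu(F)$ is Lipschitz in $v$. By \eqref{main} and Lemma \ref{lem:Q},
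\begin{align*}
|F(x,\tilde v)-F(x,v)|\lesssim{}&\frac1\la\Big(r+|\ell(x,\tilde\om)-\ell(x,\om)|+r\int_0^{\ell(x,\om)}\frac{ds}{\sqrt{d(x-s\om)}}\Big)\\
&+\frac1\la\int_0^{\ell(x,\om)}|S(x-s\om,\tilde v)-S(x-s\om,v)|\,ds .
\end{align*}
Divide by $r\la$ and integrate over $\Om\times\{|v|<R\}$. The first line stays bounded by \eqref{len4} and \eqref{len5}. The second is at most $C\int_\Om\int_{|v|<2R}|v|^{-1}|\nabla_vS|\le C_R$.

Thus $|v|^{-1}Xv\cdot\nabla_vF$ is a finite measure on $\Om\times\{0<|v|<R\}$. Each $\p_{v_i}$ is a combination of four such vector fields with bounded smooth coefficients. The set $\{v=0\}$ has codimension three, so it is removable for the bounded function $F$.
\end{proof}

\subsection{The horizon: proof of the square-root law}

\begin{proof}[Proof of Theorem \ref{thm:law}]
\textbf{Step 1. Regular points.} Let $P$ be the three-dimensional $C^1$ manifold of pairs $(p,\om)$ with $\om$ a unit tangent vector at $p$ and $\II_p(\om,\om)>0$. The map $\Phi(p,\om,s)=p-s\om$ is a submersion on $P\times(0,\infty)$. Indeed, varying $s$ and rotating $\om$ produce the tangent plane at $p$. Moving $p$ in the direction $\om$ produces a vector with normal component $-s\II_p(\om,\om)\ne0$.

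So $\Phi^{-1}(\p\Om)$ is a three-dimensional $C^1$ manifold. Where $n(\Phi)\cdot\om=0$, the vector $\p_s$ is tangent to it, so its projection to $P$ has a critical point. By the theorems of Sard and Fubini, almost every $p$ is regular.

\textbf{Step 2. The horizon.} Fix a regular $p$, write $n=n(p)$ and $x_r=p-rn$, and let $g$ be as in \eqref{graph}. Fix a small $\e>0$, and let $r\le\e^2$. We parametrize directions by a unit tangent vector $e$ and a slope $\beta\in\R$:
\[
-\om=\frac{e+\beta n}{\sqrt{1+\beta^2}},\qquad d\om=(1+\beta^2)^{-3/2}\,d\beta\,de .
\]
At horizontal distance $t$, the backward ray from $x_r$ has height $-r+\beta t$. Define the slope of the horizon by
\[
\beta_r(e)=\inf_{0<t\le\e}\frac{g(te)+r}{t},\qquad r\ge0 .
\]

If $\beta<\beta_0$, the rays from $p$ and $x_r$ both have length at least $\e$. If $\beta>\beta_r$, both have length at most $2\e$. By \eqref{pointwise}, \eqref{len3} and \eqref{len5}, these directions contribute
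\begin{equation}\label{outside}
O\big(r/\e+r|\log r|+\e\sqrt r\big)
\end{equation}
to $m_\varphi(x_r)-m_\varphi(p)$.

The remaining window satisfies $0\le\beta_r-\beta_0\lesssim\sqrt r$. To see this, note that $\beta_r\le g(te)/t+\sqrt r$ for $t\ge\sqrt r$. For $t\le\sqrt r$ we have $|g(te)|/t\lesssim\sqrt r$, and the choice $t=\sqrt r$ gives $\beta_r\le C\sqrt r$.

We now find the limit of $(\beta_r-\beta_0)/\sqrt r$. Suppose first that $g(te)\le0$ for some $t\in(0,\e]$. Then the infimum $\beta_0$ is attained at some $t_0>0$, so $\beta_r-\beta_0\le r/t_0$. Otherwise $\beta_0=0$, and $g(te)=\frac12\II_p(e,e)t^2+o(t^2)$ gives $\beta_r/\sqrt r\to\sqrt{2\II_p(e,e)}$. Let $E_\e$ be the set of $e$ with $\II_p(e,e)>0$ and $g(te)>0$ on $(0,\e]$. We have shown that
\begin{equation}\label{window}
\frac{\beta_r(e)-\beta_0(e)}{\sqrt r}\to
\begin{cases}\sqrt{2\II_p(e,e)},&e\in E_\e,\\0,&e\notin E_\e.\end{cases}
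\end{equation}

\textbf{Step 3. The limit.} Let $e\in E_\e$ be such that the tangent ray $p+te$ first meets the wall transversally. This holds for a.e.\ $e\in E_\e$. Let $0<\beta<\beta_r$. Then $n\cdot v<0$, so $F(p,v)=W(p,v)$. On the other hand, the ray from $x_r$ stays in $\Om$ up to horizontal distance $\e$. By transversality, $\ell(x_r,\om)\to\ell(p,-e)$ as $r\to0$, uniformly in such $\beta$. Lemma \ref{lem:cont} and \eqref{Duhamel} give
\[
F(x_r,v)-F(p,v)\to[F](p,-\la e).
\]
By \eqref{window} and dominated convergence, the contribution of the window, divided by $\sqrt r$, tends to
\[
\int_{E_\e}\int_0^\infty\sqrt{2\II_p(e,e)}\ \varphi(-\la e)\,[F](p,-\la e)\,\la^2\,d\la\,de .
\]
As $\e\downarrow0$, the sets $E_\e$ increase to $\{\II_p(e,e)>0\}$, and this integral tends to $c_\varphi(p)$. Together with \eqref{outside}, this proves \eqref{law}.
\end{proof}

\subsection{Optimality}
Steady solutions with a jump were constructed in \cite{EGKM}. Here we need the jump to have a non-zero integral. We obtain this by heating a small patch of the wall.

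\begin{proof}[Proof of Theorem \ref{thm:sharp}]
A bounded connected smooth domain with $\II\le0$ everywhere is convex. So $\II_p$ has a positive eigenvalue on a non-empty open part of $\p\Om$. Fix a regular point $p$ there.

We may assume $\e\le\min\{\e_0,\frac12\}$. Let $T_n=1+\e\vartheta_n$, where $\vartheta_n$ is smooth, $0\le\vartheta_n\le1$, $\vartheta_n(p)=1$, and the supports shrink to $\{p\}$. Lemmas \ref{lem:EGKM} and \ref{lem:rep} give solutions $F_n$ with $\theta=\frac14$ and a common $A$. By Lemma \ref{lem:compact}, a subsequence converges pointwise to a solution $F$. Its wall temperature is $1+\e$ at $p$ and $1$ elsewhere.

The uniqueness in Lemma \ref{lem:EGKM}, for $T\equiv1$, gives $F=M_1$ a.e.\ and $J=1$ a.e. Then \eqref{Duhamel}, \eqref{polar} and \eqref{area} show that $J\equiv1$, and that $F(z,\cdot)=M_1$ a.e.\ for every $z\in\Om$. Using \eqref{Duhamel} once more, $F(p,v)=M_1(v)$ whenever $\ell(p,\om)>0$. Hence $[F_n](p,v)\to M_1(v)-M_{1+\e}(v)$. Since $\int_0^\infty M_T\la^2d\la=(8\pi T)^{-1/2}$, the coefficient $c_1(p)$ of the density of $F_n$ tends to
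\[
\frac{1-(1+\e)^{-1/2}}{\sqrt{8\pi}}\int_{\{\II_p(e,e)>0\}}\sqrt{2\II_p(e,e)}\,de>0 .
\]
Fix $n$ with $c_1(p)>0$. By \eqref{law}, the density $m_1$ of $F_n$ is not $C^{0,\beta}$ at $p$ for any $\beta>\frac12$.

Finally, the restriction of $\ell$ to $P$ is continuous at each pair whose exit is transversal. By Lemma \ref{lem:cont} and dominated convergence, $c_1$ is continuous at the regular point $p$. So \eqref{law} holds with $c_1(q)>0$ for a.e.\ $q\in\p\Om$ near $p$. Suppose that $m_1\in H^1(\Om)$. Then $r\mapsto m_1(q-rn(q))$ is in $H^1$ near $r=0$ for a.e.\ $q$. The Cauchy--Schwarz inequality makes its increment $o(\sqrt r)$, which is a contradiction.
\end{proof}

\end{document}
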